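\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conds}[thm]{Condition}
\numberwithin{equation}{section}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\widehat{\mathfrak q}}
\newcommand{\p}{\widehat{\mathfrak p}}
\newcommand{\bb}{\mathfrak b}
\newcommand{\e}{\mathbf e}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\IG}{\operatorname{IG}}

\title[Singularities of quantum cohomology]{Singularities of quantum cohomology, Fukaya categories and quantum Massey products}
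\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fukaya category, quantum cohomology, matrix factorization, quantum Massey product}

\begin{document}

\begin{abstract}
We study how far the genus zero Gromov--Witten invariants of a closed symplectic manifold determine its Lagrangian Floer theory. A local factor of quantum cohomology at which the big quantum cohomology ring is regular is the Jacobian ring of an isolated singularity $W$. We prove that the corresponding summand of the split-closed Fukaya category either vanishes or is the category of matrix factorizations of $W$, up to adding a square. Thus at such a factor homological mirror symmetry follows from the existence of one nonzero object. We also compute, at every such factor, the $A_\infty$ algebra of the diagonal, whose operations are the quantum Massey products. It is formal only if the factor is a field. In particular, the formality theorem for K\"ahler manifolds has no quantum analogue: the isotropic Grassmannian $\IG(2,6)$ has a nonvanishing sixfold quantum Massey product.
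\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

A closed symplectic manifold $(X,\omega)$ carries two algebraic structures defined by counting pseudo-holomorphic curves of genus zero. Spheres give the quantum cohomology, and discs with Lagrangian boundary give the Fukaya category. Kontsevich \cite{Ko} proposed that the first is the Hochschild cohomology of the second. This is how homological mirror symmetry implies enumerative mirror symmetry \cite{GPS}. The present paper goes in the opposite direction and recovers Floer theory from counts of spheres.

The diagonal $\Delta$ in $(N\times N,-{\rm pr}_1^*\omega_N+{\rm pr}_2^*\omega_N)$ is a basic test case. Using the anti-symplectic involution which exchanges the factors, Fukaya, Oh, Ohta and Ono proved that $\Delta$ is unobstructed and that its Floer cohomology ring is $QH(N)$ \cite[Theorem 1.9]{FOOO2}. They obtained an $A_\infty$ structure on $QH(N)$ for every closed $N$ \cite[Corollary 1.10]{FOOO2}. Its higher operations are the \emph{quantum Massey products}, which go back to \cite{Fu,RT}. The construction leaves open what these operations are. For a K\"ahler manifold the classical ones vanish \cite{DGMS}, and one might expect the same of the quantum ones.

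Let $\Lambda$ be the Novikov field over $\mathbb C$, which is algebraically closed. All gradings are modulo $2$. Fix a bulk class $\bb\in H^{\ev}(X;\Lambda_+)$, for instance $\bb=0$. The ring $QH^{\ev}_\bb(X)$ is a product of local algebras, which we call its \emph{factors}. We write $e_A$ for the unit of a factor $A$. Replacing $\bb$ by $\bb+t$, where $t$ is a formal variable in $H^{\ev}(X;\Lambda)$, gives the big quantum cohomology ring. Each factor $A$ lifts uniquely to a local factor $\widetilde Q_A$ of that ring.

\begin{defn}
The factor $A$ is \emph{regular} if $\widetilde Q_A$ is a regular local ring.
\end{defn}

A factor which is a field is regular. So are the factors of compact toric manifolds, as follows from \cite{FOOO3}, and those of coadjoint varieties \cite{CMPS,PeS}. A regular factor is a Jacobian ring \cite{He}:
$$
A\cong\Jac(W)=\Lambda[[x_1,\dots,x_n]]/(\partial_1W,\dots,\partial_nW).
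$$
The series $W$, which we call a \emph{potential} of $A$, is read off from the Gromov--Witten invariants. See Proposition \ref{prop:potential}. The case $n=0$ is that of a field.

Take any finite collection of weakly unobstructed Lagrangian submanifolds of $X$ on which the potential function of \cite{FOOO1} has the same value. Let $\F$ be the split-closed triangulated envelope of their Fukaya category. The idempotents $e_A$ decompose it as $\F=\bigoplus_A\F_A$. We write $\MF(W)$ for the dg category of matrix factorizations of $W$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a closed symplectic manifold of dimension $2d$, and let $A$ be a regular factor of $QH^{\ev}_\bb(X)$ with potential $W(x_1,\dots,x_n)$. If $\F_A\neq0$, there is a quasi-equivalence of $A_\infty$ categories
$$
\F_A\simeq
\begin{cases}
\MF(W)&\text{if } n\equiv d\mod 2,\\
\MF(W+z^2)&\text{otherwise.}
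\end{cases}
$$
\end{thm}

We assume nothing about the topology of the Lagrangian submanifolds or the positivity of $X$. No mirror has to be constructed, and no disc has to be counted.

\begin{cor}\label{cor:gen}
Let $A$ be a regular factor with $\F_A\ne0$.
\begin{enumerate}
\item Every nonzero object split-generates $\F_A$. In particular, two Lagrangian submanifolds of the collection which have nonzero components in $\F_A$ have nonzero mutual Floer cohomology.
\item The closed-open map $A\to HH^*(\F_A)$ and the open-closed map $HH_*(\F_A)\to A$ are isomorphisms.
\end{enumerate}
\end{cor}

Theorem \ref{thm:main} does not produce Lagrangian submanifolds. In $N\times N$, however, the diagonal is always available. Let $\mathcal A(N)$ be its $A_\infty$ algebra over $\Lambda$, deformed by any bounding cochain. We use the de Rham version of the construction, whereas \cite{FOOO2} uses singular chains. Up to quasi-isomorphism, $\mathcal A(N)$ is a product of algebras $\mathcal A(N)_A$ indexed by the factors of $QH^{\ev}(N)$.

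Given $W$, write $W(x)-W(y)=\sum_i(x_i-y_i)w_i(x,y)$. Let $\mathcal D_W$ be the dg algebra generated over $\Lambda[[x,y]]$ by odd elements $\xi_i,\theta_i$ with
\begin{equation}\label{eq:DW}
[\xi_i,\xi_j]=[\theta_i,\theta_j]=0,\quad[\xi_i,\theta_j]=\delta_{ij},\quad d\xi_i=x_i-y_i,\quad d\theta_i=w_i.
\end{equation}
It is the endomorphism algebra of the diagonal factorization of $W(x)-W(y)$.

\begin{thm}\label{thm:diag}
Let $N$ be a closed symplectic manifold, and let $A$ be a regular factor of $QH^{\ev}(N)$ with potential $W$.
\begin{enumerate}
\item $\mathcal A(N)_A$ is quasi-isomorphic to $\mathcal D_W$.
\item The corresponding summand of $\Delta$ split-generates a direct summand of the Fukaya category of $N\times N$, equivalent to $\MF(W(x)-W(y))$.
\item $\mathcal A(N)_A$ is formal if and only if $A$ is a field.
\end{enumerate}
\end{thm}

So at a regular factor all quantum Massey products are determined by Gromov--Witten invariants. In the simplest singular case there is a closed formula. We write $\GW_4$ for the genus zero four-point invariant, summed over all classes with Novikov weights.

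\begin{thm}\label{thm:six}
In Theorem \ref{thm:diag}, suppose that $A=\Lambda[v]/(v^2)$, and put
$$
\nu=\GW_4(v,v,v,v)\Big/\int_Nv.
$$
Then $\nu\ne0$, and $\mathcal A(N)_A$ has a minimal model with
$$
\m_3=\m_4=\m_5=0,\qquad \m_6(v,v,v,v,v,v)=-\frac{\nu^2}{12}\,e_A.
$$
If $v$ and the bounding cochain are real, then the Massey product $\langle v,v,v,v,v,v\rangle$ over the real Novikov field is defined and does not contain $0$.
\end{thm}

Let $\IG(2,2r)$ be the Grassmannian of isotropic planes in a complex symplectic vector space of dimension $2r$. It is a homogeneous Fano manifold.

\begin{cor}\label{cor:IG}
Let $r\ge3$.
\begin{enumerate}
\item The algebra $\mathcal A(\IG(2,2r))$ is not formal. Over the real Novikov field, $\IG(2,6)$ has a sixfold quantum Massey product which does not contain $0$.
\item The summand of the Fukaya category of $\IG(2,2r)$ at the non-reduced factor is $\MF(x^r)$, and is split-generated by a Lagrangian sphere.
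\item Any two Lagrangian spheres in $\IG(2,2r)$ intersect, although they are null-homologous.
\end{enumerate}
\end{cor}

\begin{rem}
Regularity cannot be weakened to generic semisimplicity of big quantum cohomology. The cubic surface has the latter property \cite{Ba}. It contains an $A_3$ chain of Lagrangian spheres whose Floer cohomology rings are local \cite{BM}. The three spheres therefore lie in one summand, but the outer two are disjoint.
\end{rem}

We now describe the relation to earlier work. For a factor which is a field, generation by any nonzero object is known. See \cite{Sh1} in the monotone case and \cite{AFOOO} in general. At degenerate critical points, the comparisons with matrix factorizations known to us start from a particular torus or immersed sphere and use its discs or its symmetries \cite{Se,Sh1,CHL,EL}. Ganatra's automatic generation theorem \cite{Ga} starts from a subcategory already known to be homologically smooth. In Theorem \ref{thm:main} both smoothness and the existence of a point-like object are conclusions. Quantum Massey products of mapping tori were used by Rubin-Blaier \cite{RB}. We know of no earlier K\"ahler manifold $N$ for which $\mathcal A(N)$ was shown to be non-formal in characteristic zero.

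The proof rests on a Legendre transform. Bulk deformation gives a family of curved $A_\infty$ algebras with parameters $t$. Koszul duality trades these for dual parameters $x$, over which the undeformed category becomes linear. At a regular factor the relations of big quantum cohomology say that the new family is constant, apart from the scalar curvature $W(x)$. This splits off $\MF(W)$ as a tensor factor, and the Cardy relation forces the other factor to be trivial.

Legendre transforms of families of categories were proposed by Kapustin and Rozansky \cite{KR} and by Teleman \cite{Te}. Pomerleano and Seidel \cite{PoS} used a Koszul construction of this kind to study the quantum connection. Our use of the Cardy relation adapts an argument of Moore and Segal \cite{MS} from the semisimple case. The Floer theory which we need is quoted from the preprint \cite{AFOOO}, in the form stated in Theorem \ref{thm:floer} and Remark \ref{rem:formal}.

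Section \ref{sec:pre} collects conventions and quoted results. In Section \ref{sec:pot} we construct the potential. Section \ref{sec:leg} is purely algebraic and contains the Legendre transform. Theorems \ref{thm:main} and \ref{thm:diag} and Corollary \ref{cor:gen} are proved in Section \ref{sec:proofs}. Theorem \ref{thm:six} and Corollary \ref{cor:IG} are proved in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:pre}

\subsection{$A_\infty$ algebras}
We follow the sign conventions of \cite{FOOO1} and put $|a|'=|a|-1$. Our $A_\infty$ algebras have a strict unit $\e$, so that $\m_2(\e,a)=(-1)^{|a|}\m_2(a,\e)=a$. A dg algebra is an $A_\infty$ algebra with $\m_1=d$ and $\m_2(a,a')=(-1)^{|a|}aa'$. The tensor product of a dg algebra $C$ with an $A_\infty$ algebra has the operations
\begin{equation}\label{eq:tensor}
\m_k(c_1a_1,\dots,c_ka_k)=(-1)^{\sum_i|c_i|(1+|a_1|'+\dots+|a_{i-1}|')}c_1\cdots c_k\,\m_k(a_1,\dots,a_k),
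\end{equation}
with the extra term $(dc_1)a_1$ when $k=1$.

In this paper the word \emph{filtered} refers to the order in formal variables, and not to energy. A filtered $A_\infty$ algebra $M$ has a complete filtration $M=F^0\supset F^1\supset\cdots$ such that
$$
\m_k(F^{j_1},\dots,F^{j_k})\subset F^{j_1+\dots+j_k},\qquad \m_0\in F^1.
$$
Filtered cochains and homomorphisms are defined by the same conditions. A \emph{Maurer--Cartan element} is an odd $b\in F^1$ with $\sum_k\m_k(b,\dots,b)=0$. Inserting it in all positions gives an uncurved structure $\m^b$.

For a finite dimensional graded vector space $V$, we also allow Maurer--Cartan elements of $\End(V)\otimes M$ which are strictly triangular modulo $F^1$. The sums still converge, since a product of $\dim V$ strictly triangular matrices vanishes. A filtered isomorphism $f$ takes such a $b$ to $f_*b=\sum f_k(b,\dots,b)$ and identifies the twisted algebras.

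\begin{lem}\label{lem:MC}
Let $M$ be a filtered $A_\infty$ algebra such that $(F^k/F^{k+1},\m_1)$ is acyclic for all $k\ge1$.
\begin{enumerate}
\item There is a Maurer--Cartan element $b\in F^1$, and $(M,\m^b)\to F^0/F^1$ is a quasi-isomorphism.
\item Any two Maurer--Cartan elements in $F^1$ are joined by a closed morphism lying in $\e+F^1$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $b\in F^1$ is odd and $\m_0^b\in F^k$. Since $\m_1^b\m_0^b=0$, there is $c\in F^k$ with $\m_0^b+\m_1c\in F^{k+1}$. Then $\m_0^{b+c}\in F^{k+1}$. Starting from $0$ and passing to the limit gives a Maurer--Cartan element.

For Maurer--Cartan elements $b,b'$, the complex $(F^1,\m_1^{b,b'})$ is complete and has acyclic graded pieces. It is therefore acyclic, which finishes (1). In particular the cycle $\m_1^{b,b'}\e\in F^1$ is a boundary in $F^1$, which gives (2).
\end{proof}

We use normalized Hochschild cochains, that is, cochains which vanish when an argument is $\e$. They may have components of all lengths. The differential $\delta=[\m,\cdot]$ satisfies the Leibniz rule for the cup product
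$$
\varphi\cup\psi=\sum\pm\,\m(\dots,\varphi(\dots),\dots,\psi(\dots),\dots),
$$
also when $\m_0\neq0$. See \cite{Ge}.

For an uncurved algebra $B$, let $D^\pi(B)$ be its split-closed triangulated envelope. Hochschild homology and the algebra $C^*(B)$ of Hochschild cochains depend, up to quasi-isomorphism, only on $D^\pi(B)$ \cite{Ke}. The part of length zero gives a ring homomorphism from $HH^*(B)$ to the graded center of $H(B)$. An element $a\in H(B)$ has a class $[a]\in HH_*(B)$, and graded commutators have class zero.

If $\dim H(B)<\infty$, then $HH_*(B)$ carries the Mukai pairing. We use the following properties \cite{Shk,PV,Sh2}.
\begin{enumerate}
\item[(M1)] It depends only on $D^\pi(B)$. For dg algebras it is multiplicative, up to sign, under the K\"unneth map $\times:HH_*(B)\otimes HH_*(B')\to HH_*(B\otimes B')$.
\item[(M2)] For homogeneous $a,a'\in H(B)$, the number $\langle[a],[a']\rangle_{\rm Muk}$ is, up to sign, the supertrace of $u\mapsto\pm\,a'ua$ on $H(B)$.
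\end{enumerate}

\subsection{Matrix factorizations}
Let $W\in\Lambda[[x_1,\dots,x_n]]$ have order at least two and finite dimensional Jacobian ring. A matrix factorization consists of a finite dimensional graded vector space $U$ and an odd $\gamma\in\End(U)[[x]]$ with $\gamma^2=W$. This is the Maurer--Cartan equation for the curvature $W$.

Write $W=\sum x_iW_i$. On the exterior algebra $\bigwedge(\eta_1,\dots,\eta_n)$, put $\bar\eta_i=\partial/\partial\eta_i$. The factorization
\begin{equation}\label{eq:kstab}
\gamma_W=-\sum_i(x_i\bar\eta_i+W_i\eta_i)
\end{equation}
is the stabilized residue field. Let $S_W$ be its endomorphism dg algebra. Each $x_i$ is exact in $S_W$. Let $\Cl_1$ be the Clifford algebra on one odd generator with square $1$.

\begin{thm}[\cite{Dy}; see also \cite{PV}]\label{thm:MF}\
\begin{enumerate}
\item $\MF(W)\simeq D^\pi(S_W)$, and this category is homologically smooth and proper. Moreover $S_{W+z^2}\simeq\Cl_1\otimes S_W$.
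\item Multiplication by scalars induces $\Jac(W)\cong HH^*(S_W)$. Over this ring $HH_*(S_W)$ is free on one generator $\varpi$ of parity $n$.
\item $C^*(S_W)$ is quasi-isomorphic to $\mathcal D_W$ as a dg algebra, compatibly with the classes $x_i$.
\end{enumerate}
\end{thm}

When $n=0$ we put $W=0$ and $S_W=\Lambda$.

\subsection{Review of the Fukaya category}
We fix a class $st\in H^2(X;\Z_2)$ and suppress it from the notation. A sphere of class $\alpha$ enters the quantum product $*$ with the sign $(-1)^{st(\alpha)}$.

Consider finitely many closed oriented Lagrangian submanifolds, pairwise equal or transverse. Each has a relative spin structure for $st$ and a weak bounding cochain for $\bb$, and all have the same potential value $\lambda$. Let $B$ be the direct sum of their Floer cochain complexes over $\Lambda$, with $\lambda\e$ subtracted from the curvature. Then $B$ is uncurved, $\dim H(B)<\infty$, and $\F=D^\pi(B)$.

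\begin{thm}[\cite{AFOOO}]\label{thm:floer}\
\begin{enumerate}
\item Let $v_1,\dots,v_n\in H^{\ev}(X;\Lambda)$. The bulk class $\bb+\sum t_iv_i$ defines a strictly unital curved deformation $(B[[t]],\m_t)$ of $B$. There is a unital homomorphism of $\Lambda[[t]]$-algebras
$$
\q:QH_{\bb+\sum t_iv_i}(X)\longrightarrow HH^*(B[[t]],\m_t)
$$
with $\q(v_i)=[\partial\m_t/\partial t_i]$. The cochains here are $\Lambda[[t]]$-linear.
\item At $t=0$ there is a map $\p:HH_*(B)\to QH_\bb(X)$ of parity $d$ such that $\p(\q(g)\cap\alpha)=g*\p(\alpha)$ for even $g$.
\item The pairing $(a,a')\mapsto\int_X\p[aa']$ on $H(B)$ is nondegenerate.
\item \emph{(Cardy relation.)} For homogeneous $\alpha,\alpha'\in HH_*(B)$,
$$
\int_X\p(\alpha)*\p(\alpha')=\pm\langle\alpha,\alpha'\rangle_{\rm Muk}.
$$
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:formal}
We use (1) with formal parameters in the bulk class. The operations $\m_t$, the map $\q$ and the homotopy which makes $\q$ multiplicative are sums over the number $\ell$ of additional interior marked points. The $\ell$-th term is $\ell$-linear in the bulk class, and the identities hold in each degree separately. So they hold as identities of power series in $t$. The bounding cochains are kept fixed, and are not required to deform with $t$. Statement (3) is Poincar\'e duality in Floer cohomology, combined with the duality between $\p$ and $\q$.
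\end{rem}

By the five lemma, (3) holds for morphisms between any two objects of $\F$. The idempotents $\q(e_A)$ split $B$, up to quasi-isomorphism, as a product $\prod_AB_A$. Hochschild homology and cohomology split accordingly, and $\F_A=D^\pi(B_A)$.

\section{The potential of a regular factor}\label{sec:pot}

The next proposition is a form of a theorem of Hertling \cite{He}, and the argument for its last assertion comes from \cite{HMT}. We include a proof because we need particular coordinates.

Let $A$ be a factor with maximal ideal $\mathfrak n$. Choose $v_1,\dots,v_n\in H^{\ev}(X;\Lambda)$ whose components in $A$ lie in $\mathfrak n$ and give a basis of $\mathfrak n/\mathfrak n^2$. If $n\ge1$, we take the component of $v_1$ in every other factor to be the unit. Let $Q$ be the even quantum cohomology ring over $\Lambda[[t_1,\dots,t_n]]$ with bulk class $\bb+\sum t_iv_i$. Write $Q=Q_A\times Q'$, where $Q_A$ lifts $A$.

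\begin{prop}\label{prop:potential}
If $A$ is regular, then $x_i\mapsto v_i$ defines an isomorphism $\Lambda[[x]]\cong Q_A$. Under it we have
\begin{equation}\label{eq:legendre}
t_i=-\partial_iW(x),\qquad i=1,\dots,n,
\end{equation}
for a unique series $W$ of order at least three. In particular $A\cong\Jac(W)$. Moreover $e_A*QH_\bb^{\rm odd}(X)=0$.
\end{prop}

\begin{proof}
Extend $v_1,\dots,v_n$ to a basis $v_1,\dots,v_m$ of $H^{\ev}(X;\Lambda)$, so that for $j>n$ the component of $v_j$ in $A$ lies in $\Lambda+\mathfrak n^2$. Let $t_1,\dots,t_m$ be the dual coordinates, and let $p_i\in\widetilde Q_A$ be the image of $v_i$. The regular local ring $\widetilde Q_A$ is finite and free over $\Lambda[[t_1,\dots,t_m]]$. Hence it is a power series ring in $m$ variables.

We claim that $\sum dp_i\wedge dt_i=0$. Let $C_i$ be big quantum multiplication by $v_i$. The symmetry of Gromov--Witten invariants gives $\partial_jC_i=\partial_iC_j$, where $\partial_j=\partial/\partial t_j$. These derivations extend to the fraction field of $\widetilde Q_A$, which is a finite separable extension of that of $\Lambda[[t_1,\dots,t_m]]$. Over this field there is a projector $\pi$ of rank one with $C_i\pi=\pi C_i=p_i\pi$. The operator $\partial_j\pi$ is off-diagonal with respect to $\pi$, so $\tr((\partial_j\pi)C_i)=0$. Therefore
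$$
\partial_jp_i=\partial_j\tr(\pi C_i)=\tr(\pi\,\partial_jC_i)=\partial_ip_j,
$$
which proves the claim.

The differentials $dp_i,dt_i$ span the cotangent space of $\widetilde Q_A$. They thus embed the tangent space $\mathcal T$ as a Lagrangian subspace of $\Lambda^{2m}$. The intersection of $\mathcal T$ with $\{dt=0\}$ is the tangent space of $A$. On it $dp_1,\dots,dp_n$ are coordinates, and $dp_j=0$ for $j>n$. By isotropy, $dt_1,\dots,dt_n$ vanish on $\mathcal T$. It follows that $p_1,\dots,p_n,t_{n+1},\dots,t_m$ is a regular system of parameters.

Setting $t_j=0$ for $j>n$ gives $Q_A=\Lambda[[p_1,\dots,p_n]]$. The form $\sum_{i\le n}t_i\,dp_i$ is closed, so it equals $-dW$ for a unique $W$ without constant term. The order of $W$ is at least three because $t_i$ and $dt_i$ vanish at the closed point for $i\le n$.

Finally, consider two odd classes in the summand of quantum cohomology cut out by the unit of $Q_A$. Their product is a nilpotent element of the domain $Q_A$, and hence is zero. By Poincar\'e duality the odd part of this summand vanishes. Now set $t=0$.
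\end{proof}

A \emph{potential} of $A$ is any series $W$ obtained in this way.

\section{The Legendre transform of a family of $A_\infty$ algebras}\label{sec:leg}

Let $n\ge1$ and $R=\Lambda[[t_1,\dots,t_n]]$. In this section we assume only the following.

\begin{conds}\label{cond}\
\begin{enumerate}
\item $B$ is an uncurved $A_\infty$ algebra with $\dim H(B)<\infty$, and $(B[[t]],\m_t)$ is a strictly unital curved deformation of it over $R$.
\item $Q=Q_A\times Q'$ is a commutative algebra, finite and free over $R$, with elements $v_1,\dots,v_n$. The map $x_i\mapsto v_i$ is an isomorphism $\Lambda[[x]]\cong Q_A$, under which \eqref{eq:legendre} holds for some $W$ of order at least two. The element $v_1$ is invertible in $Q'$.
\item $\q:Q\to HH^{\ev}(B[[t]],\m_t)$ is a unital homomorphism of $R$-algebras with $\q(v_i)=[\partial\m_t/\partial t_i]$.
\end{enumerate}
\end{conds}

Let $\bar v_i\in H(B)$ be the part of length zero of $\q(v_i)$ at $t=0$. Let $B_A$ be the direct factor of $B$ cut out by the unit of $Q_A$. All $\bar v_i$ are nilpotent on $H(B_A)$, and $\bar v_1$ is invertible on the complementary factor.

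\begin{thm}\label{thm:split}
There are a dg algebra $B_0$ with $\dim H(B_0)<\infty$ and a quasi-equivalence
$$
D^\pi(B_A)\simeq D^\pi(B_0\otimes S_W).
$$
Under it, the class $\q(v_i)|_{t=0}\in HH^*(B_A)$ corresponds to multiplication by $x_i$.
\end{thm}

The proof occupies the rest of this section. We put $M=B[[t,x]]$ and filter it by the order in $(t,x)$. If $g\in\Lambda[[t,x]]$ has no constant term, then $\m_t+g$ denotes the $A_\infty$ structure on $M$ obtained by adding $g\e$ to the curvature. We write $t\cdot x=\sum t_ix_i$.

\subsection{Triviality of the transformed family}

\begin{lem}\label{lem:triv}
There is a strictly unital, $\Lambda[[x]]$-linear, filtered $A_\infty$ isomorphism
$$
f:(M,\m_t-t\cdot x)\longrightarrow(M,\m_t+W(x))
$$
which is the identity modulo $x$.
\end{lem}

We emphasize that $f$ is not linear over $R$.

\begin{proof}
Put $\mu=\m_t-t\cdot x-W(x)$ and $\delta=[\mu,\cdot]$. There are $G_{ij}\in Q[[x]]$ such that
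\begin{equation}\label{eq:G}
t_i+\partial_iW(x)=\sum_j(v_j-x_j)G_{ij}.
\end{equation}
Indeed, in $Q_A[[x]]=\Lambda[[v,x]]$ the left side equals $\partial_iW(x)-\partial_iW(v)$, and in $Q'[[x]]$ the element $v_1-x_1$ is invertible.

Scalar curvature does not affect the differential or the cup product of normalized $R[[x]]$-linear cochains. So $\q$ extends to a homomorphism of $R[[x]]$-algebras from $Q[[x]]=Q\otimes_RR[[x]]$ to the $R[[x]]$-linear Hochschild cohomology of $\mu$. It takes $v_j-x_j$ to the class of $\partial\mu/\partial t_j$. Let $g_{ij}$ be cocycles representing $\q(G_{ij})$. By \eqref{eq:G} there are $R[[x]]$-linear normalized cochains $h_i$ with
\begin{equation}\label{eq:KS}
-\frac{\partial\mu}{\partial x_i}=(t_i+\partial_iW)\e=\sum_j\frac{\partial\mu}{\partial t_j}\cup g_{ij}+\delta h_i.
\end{equation}

Now regard all cochains as only $\Lambda[[x]]$-linear. Then $D_j=\partial/\partial t_j:M\to M$ is a normalized cochain of length one, and $\delta D_j=-\partial\mu/\partial t_j$. By the Leibniz rule, \eqref{eq:KS} gives
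$$
\frac{\partial\mu}{\partial x_i}=\delta\psi_i,\qquad\psi_i=\pm\sum_jD_j\cup g_{ij}-h_i.
$$
The cochain $\psi_i$ is normalized and lowers the filtration by at most one. Hence $\psi=\sum x_i\psi_i$ is normalized, filtered, and zero modulo $x$. Let $\mathsf E=\sum x_i\,\partial/\partial x_i$ act on the coefficients of cochains. Then $\mathsf E\mu=[\mu,\psi]$.

Denote by $\widehat\mu$ and $\widehat\psi$ the associated coderivations of the completed bar coalgebra. Solve
$$
\mathsf E\widehat f=\widehat f\,\widehat\psi,\qquad\widehat f\equiv{\rm id}\mod x.
$$
In degree $k$ with respect to $x$ this reads $k\widehat f_{(k)}=\sum_{j\ge1}\widehat f_{(k-j)}\widehat\psi_{(j)}$. So there is a unique solution. It is a coalgebra automorphism, because $\widehat\psi$ is an even coderivation. It is filtered and strictly unital, because $\psi$ is filtered and normalized. We have
$$
\mathsf E(\widehat f\,\widehat\mu\,\widehat f^{-1})=\widehat f\,\big(\mathsf E\widehat\mu-[\widehat\mu,\widehat\psi]\big)\widehat f^{-1}=0.
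$$
Thus $\widehat f\,\widehat\mu\,\widehat f^{-1}$ is independent of $x$, and $f$ is an isomorphism from $\mu$ to $\mu|_{x=0}=\m_t$. Since $f$ is strictly unital and $\Lambda[[x]]$-linear, we may add $W(x)\e$ to both curvatures.
\end{proof}

\subsection{A model of $B_A$ over the dual variables}

Let $V=\bigwedge(\theta_1,\dots,\theta_n)$ and $\bar\theta_i=\partial/\partial\theta_i$. The operators $\theta_i,\bar\theta_i$ generate $\End(V)$.

\begin{lem}\label{lem:model}
There is a Maurer--Cartan element $b$ of $\End(V)\otimes(M,\m_t-t\cdot x)$, strictly triangular modulo $F^1$, whose twisted algebra $\mathcal E$ is quasi-isomorphic to $B_A$. Under this quasi-isomorphism $\q(v_i)|_{t=0}$ corresponds to $[x_i\e]\in HH^*(\mathcal E)$.
\end{lem}

\begin{proof}
{\bf Step 1: Construction.} Put $\kappa=\sum(x_i\theta_i-t_i\bar\theta_i)$, so that $\kappa^2=-t\cdot x$. Let $\mathcal C$ be the dg algebra $\End(V)[[t,x]]$ with differential $-[\kappa,\cdot]$. Thus
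$$
d\theta_i=t_i,\qquad d\bar\theta_i=-x_i.
$$
By strict unitality and \eqref{eq:tensor}, twisting by $\kappa\e$ removes the curvature $-t\cdot x$. The result is the completed tensor product $\mathcal C\,\widehat\otimes_R\,(B[[t]],\m_t)$.

The Koszul algebra $\mathcal K=R\otimes\bigwedge(\theta)$ is a dg subalgebra of $\mathcal C$. Filter $\mathcal K\otimes_RB[[t]]$ by the order in $(t,\theta)$. Its graded pieces of positive order are acyclic, and the piece of order zero is $B$. Lemma \ref{lem:MC} gives a Maurer--Cartan element $b_0$ whose twisted algebra $B^+$ projects quasi-isomorphically to $B$.

Put $b=\kappa\e+b_0$. Modulo $(t,x)$ it raises the exterior degree of $V$, so it is strictly triangular. We obtain strict homomorphisms
\begin{equation}\label{eq:zigzag}
B\longleftarrow B^+\longrightarrow\mathcal E.
\end{equation}

{\bf Step 2: Cohomology.} Filter $\mathcal E$ by the number of factors $\bar\theta_i$. This filtration is finite and compatible with the operations. Its spectral sequence has
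$$
E_1=\textstyle\bigwedge(\bar\theta)\otimes H(B)[[x]].
$$
The differential $d_1$ is a derivation which vanishes on $H(B)[[x]]$. By strict unitality, $d_1\bar\theta_i$ is the class of $-x_i\e-\partial b_0/\partial\theta_i$.

Let $c_i\in B$ be the coefficient of $\theta_i$ in $b_0$. The coefficient of $t_i$ in the Maurer--Cartan equation shows that $[c_i]=-\bar v_i$. Therefore $d_1\bar\theta_i=\bar v_i-x_i$, and $E_1$ is the Koszul complex of these central elements.

On the factor where $\bar v_1$ is invertible this complex is acyclic. On $H(B_A)[[x]]$ the nilpotent translation $x\mapsto x+\bar v$ identifies it with the Koszul complex of $x$. Hence $H(B)\to H(\mathcal E)$ is the projection onto $H(B_A)$, and \eqref{eq:zigzag} identifies $\mathcal E$ with $B_A$.

{\bf Step 3: Hochschild classes.} Let $\m^{\mathcal E}$ be the structure of $\mathcal E$. Differentiating it gives
$$
\frac{\partial\m^{\mathcal E}}{\partial t_i}=\Big(\frac{\partial\m_t}{\partial t_i}\Big)^b-x_i\e+\Big[\m^{\mathcal E},\frac{\partial b}{\partial t_i}\Big].
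$$
The left side is the coboundary of the $\Lambda$-linear cochain $-\partial/\partial t_i$. So $x_i\e$ is cohomologous to $(\partial\m_t/\partial t_i)^b$.

Since $\partial\m_t/\partial t_i$ is normalized, insertions of $\kappa\e$ contribute nothing, and the last cochain equals $(\partial\m_t/\partial t_i)^{b_0}$. It preserves $B^+$ and induces $\partial\m_t/\partial t_i|_{t=0}$ on the quotient $B$. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}

Let $B_0$ be the twist of $\End(V)\otimes(B[[t]],\m_t)$ by $b|_{x=0}$, regarded as an $A_\infty$ algebra over $\Lambda$. As a complex it is $\mathcal E/(x)$, which is quasi-isomorphic to the Koszul complex of $x_1,\dots,x_n$ on $\mathcal E$. Hence $\dim H(B_0)<\infty$.

By Lemma \ref{lem:triv}, the element
$$
\beta=f_*b-b|_{x=0}\in(x)B_0[[x]]
$$
solves the Maurer--Cartan equation of $B_0[[x]]$ with curvature $W$. Its twisted algebra is isomorphic to $\mathcal E$ over $\Lambda[[x]]$.

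Choose a strictly unital quasi-isomorphism from $B_0$ to a dg algebra, extend it linearly over $\Lambda[[x]]$, and push $\beta$ forward. The map of twisted algebras is a quasi-isomorphism, because it is one modulo $x$. So we may assume that $B_0$ is a dg algebra. All these maps are unital and $\Lambda[[x]]$-linear, and hence preserve the classes $[x_i\e]$.

Consider the $\Lambda[[x]]$-linear dg category of pairs $(U,\gamma)$, where $U$ is a finite dimensional graded vector space and $\gamma\in\End(U)\otimes B_0[[x]]$ is an odd element with
$$
W+d\gamma-\gamma^2=0.
$$
It contains $Y=(\Lambda,\beta)$, and $\End(Y)\simeq B_A$. It also contains $P=(\bigwedge(\eta),\gamma_W)$, with $\gamma_W$ as in \eqref{eq:kstab}. Since $\dim H(B_0)<\infty$, the inclusion $B_0\otimes S_W\subset\End(P)$ is a quasi-isomorphism. In view of Lemma \ref{lem:model}, the theorem now follows from the next lemma.

\begin{lem}\label{lem:koszul}
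The objects $Y$ and $P$ split-generate the same subcategory.
\end{lem}

\begin{proof}
Put $Y_0=Y$, and let $Y_i$ be the cone of $x_i:Y_{i-1}\to Y_{i-1}$. Then
$$
Y_n=\big(\textstyle\bigwedge(\eta),\ \beta-\sum x_i\bar\eta_i\big).
$$
Consider $\bigwedge(\eta)\otimes B_0[[x]]$ with $d\eta_i=x_i$ and curvature $W$, filtered by the order in $(x,\eta)$. It satisfies the hypothesis of Lemma \ref{lem:MC}. Both $\beta$ and $-\sum W_i\eta_i$ are Maurer--Cartan elements in $F^1$. They are therefore joined by a closed morphism in $1+F^1$, which is invertible. This says that $Y_n\cong P$. So $Y$ generates $P$.

Conversely, $H(\End(Y_{i-1}))$ is a finite dimensional $\Lambda[[x]]$-module, and so is killed by some power $x_i^k$. Hence $Y_{i-1}$ is a direct summand of the cone of $x_i^k$. By the octahedral axiom, that cone is an iterated extension of copies of $Y_i$. Thus $Y_i$ split-generates $Y_{i-1}$ for each $i$.
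\end{proof}

\begin{rem}\label{rem:simple}
A nonzero object of $\MF(W)$ is isomorphic to some $(U,\beta)$ with $U\neq0$ and $\beta\equiv0$ modulo $x$. Lemma \ref{lem:koszul} with $B_0=\End(U)$ recovers the known fact that every such object split-generates $\MF(W)$.
\end{rem}

\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:gen} and Theorem \ref{thm:diag}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n\ge1$, then Condition \ref{cond} holds by Theorem \ref{thm:floer} (1) and Proposition \ref{prop:potential}. Theorem \ref{thm:split} gives
\begin{equation}\label{eq:FA}
\F_A\simeq D^\pi(B_0\otimes S_W).
\end{equation}
If $n=0$, this holds with $B_0=B_A$. Since $\F_A\neq0$, we have $H(B_0)\ne0$. We shall show that $H(B_0)$ is simple as a graded algebra.

Identify $A$ with $\Jac(W)$. By Theorem \ref{thm:floer} (2) and Proposition \ref{prop:potential}, the map $\p$ sends $HH_*(\F_A)$ into $A$. For homogeneous $a\in H(B_0)$, put
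$$
O(a)=\p([a]\times\varpi)\in A.
$$
The last assertion of Theorem \ref{thm:split} and Theorem \ref{thm:floer} (2) give
\begin{equation}\label{eq:O}
\p([a]\times g\varpi)=g\,O(a)\qquad\text{for all }g\in A.
\end{equation}
We make two observations.

\smallskip
(a) \emph{Every nonzero graded two-sided ideal $J\subset H(B_0)$ contains a homogeneous element $a$ such that $O(a)$ is invertible.}

The algebra $H(B_0)\otimes H(S_W)$ is the endomorphism ring of an object of $\F$, and $J\otimes H(S_W)$ is a nonzero ideal in it. By Theorem \ref{thm:floer} (3) there are homogeneous $a\in J$ and $\varphi\in H(S_W)$ with $\int_X\p[a\otimes\varphi]\ne0$. Write $[\varphi]=g\varpi$. Then $g\,O(a)\neq0$ by \eqref{eq:O}. Each $x_i$ is exact in $S_W$, so $x_i\varphi=0$ and hence $x_ig=0$. Therefore $O(a)$ does not lie in the maximal ideal.

\smallskip
(b) \emph{If $O(a)$ and $O(a')$ are invertible, then $\langle[a],[a']\rangle_{\rm Muk}\ne0$.}

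Choose $g\in A$ with $\int_Xg\,O(a)O(a')\neq0$. By \eqref{eq:O}, the Cardy relation and (M1), this number equals
$$
\pm\langle[a],[a']\rangle_{\rm Muk}\,\langle g\varpi,\varpi\rangle_{\rm Muk}.
$$

\smallskip
The radical of $H(B_0)$ is a nilpotent graded ideal. For $a$ in the radical, (M2) gives $\langle[a],[a]\rangle_{\rm Muk}=0$. By (a) and (b) the radical is zero. So $H(B_0)$ is a product of simple graded algebras. For $a,a'$ in different factors of this product, (M2) gives $\langle[a],[a']\rangle_{\rm Muk}=0$. By (a) and (b) again, there is only one factor.

Since $\Lambda$ is algebraically closed, $H(B_0)$ is $\End(U)$ or $\End(U)\otimes\Cl_1$ for a graded vector space $U$. These algebras are separable. Their Hochschild cohomology in positive length therefore vanishes, and $B_0$ is formal. By \eqref{eq:FA} and Theorem \ref{thm:MF} (1), the category $\F_A$ is $\MF(W)$ in the first case and $\MF(W+z^2)$ in the second.

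It remains to decide the case. Take $a$ with $O(a)$ invertible. Since $O(a)$ is even, $|a|\equiv d+n$, and clearly $[a]\ne0$. In $\End(U)$ every odd element is a sum of graded commutators. In $\End(U)\otimes\Cl_1$ the same holds for every even element. So the first case occurs exactly when $d+n$ is even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Statement (1) follows from Theorem \ref{thm:main} and Remark \ref{rem:simple}. By Theorem \ref{thm:MF} (2), $HH^*(\F_A)\cong\Jac(W)$, and $\q$ takes $v_i$ to $x_i$. So $\q$ is an isomorphism. By (a) and \eqref{eq:O}, the map $\p$ is onto $A$. It is an isomorphism because the dimensions agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diag}]
(1) Take $X=N\times N$ and $st={\rm pr}_1^*w_2(N)$, as in \cite{FOOO2}, and put $B=\mathcal A(N)$. The product formula for Gromov--Witten classes \cite{HS} and the unit axiom show that
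$$
{\rm pr}_2^*:QH_t(N)\longrightarrow QH_{{\rm pr}_2^*t}(X)
$$
is a ring homomorphism. Indeed, the product formula expresses the Gromov--Witten classes of $X$ as cup products of those of its two factors. A genus zero class of the first factor, all of whose insertions but one are $1$, is the classical integral of the remaining insertion.

Compose ${\rm pr}_2^*$ with $\q$. At $t=0$, the part of length zero is a ring homomorphism $QH(N)\to H(B)$. On cochains it reduces, modulo terms of positive energy, to the identification of $N$ with $\Delta$. It is therefore an isomorphism. By the last assertion of Proposition \ref{prop:potential}, it restricts to an isomorphism
\begin{equation}\label{eq:iso}
\Jac(W)=A\longrightarrow H(B_A),\qquad x_i\mapsto\bar v_i.
\end{equation}
This proves (1) when $n=0$.

For $n\ge1$, Condition \ref{cond} holds for the ring $Q$ of the manifold $N$ and the homomorphism $\q\circ{\rm pr}_2^*$. Using Theorems \ref{thm:MF} (3) and \ref{thm:split}, we obtain a chain of $A_\infty$ homomorphisms
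$$
\mathcal D_W\simeq C^*(S_W)\longrightarrow C^*(B_0\otimes S_W)\simeq C^*(B_A)\longrightarrow B_A.
$$
The first arrow extends a cochain by multiplying the components in $B_0$. The last takes the part of length zero. On cohomology the composite is unital and sends $x_i$ to $\bar v_i$. So it induces \eqref{eq:iso} and is a quasi-isomorphism.

(2) By Remark \ref{rem:simple}, the diagonal factorization split-generates its category. Thus (1) gives
\begin{equation}\label{eq:square}
D^\pi(B_A)\simeq\MF(W(x)-W(y)).
\end{equation}
This category is smooth and proper, so it is an admissible subcategory of any $\F$ which contains $\Delta$. Its left and right orthogonals coincide by Theorem \ref{thm:floer} (3). Hence it is a direct summand.

(3) If $A$ is a field, the algebra is formal. In general, \eqref{eq:square} and Theorem \ref{thm:MF} (2) give $HH^{\rm odd}(B_A)=0$. If $B_A$ were formal, this group would contain the space of derivations of $A$.

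Suppose that $A$ is not a field. Choose a nonzero element $s$ annihilated by $\mathfrak n$, and a nonzero linear form $\ell$ on $A$ which vanishes on $\Lambda+\mathfrak n^2$. Then $a\mapsto\ell(a)s$ is a nonzero derivation. So $B_A$ is not formal.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Calculation of a quantum Massey product}

\begin{proof}[Proof of Theorem \ref{thm:six}]
{\bf Step 1: The potential.} Put $e'=1-e_A$, and take $v_1=v+e'$ in Section \ref{sec:pot}. Since $\dim A=2$, the relation \eqref{eq:legendre} has the form $t=x^2/\nu'+O(x^3)$ with $\nu'\ne0$. So the trace of $x^2$ on the free $\Lambda[[t]]$-module $Q_A$ is $2\nu't+O(t^2)$.

This trace is also $\tr(\pi C^2)$, where $C$ is multiplication by $v_1$ on $Q$ and $\pi$ is the projector to $Q_A$. As in Proposition \ref{prop:potential}, its derivative is $2\tr(\pi C\,\partial_tC)$. At $t=0$ the operator $\pi C$ has rank one, and sends $a$ to $v\int_N(a*v)/\int_Nv$. Therefore
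$$
\nu'=\GW_4(v_1,v_1,v,v)\Big/\int_Nv.
$$
Differentiating associativity shows that, for even classes,
$$
\GW_4(a_1*a_2,a_3,a_4,u)+\GW_4(a_1,a_2,a_3*a_4,u)
$$
is symmetric in $a_1,\dots,a_4$. Comparing the orders $(e',e',v,v)$ and $(e',v,e',v)$ gives $\GW_4(e',v,v,u)=0$ for all even $u$. Hence $\nu'=\nu$.

After a change of variable $x\mapsto x+O(x^2)$, which fixes the class $v$, we may assume that $W=-x^3/(3\nu)$.

{\bf Step 2: The minimal model.} Rename the two variables in \eqref{eq:DW} as $x+h/2$ and $x-h/2$. Then $\mathcal D_W$ has
$$
d\xi=h,\qquad d\theta=-\frac1\nu\Big(x^2+\frac{h^2}{12}\Big).
$$
We build a strictly unital minimal model on $A$, with a quasi-isomorphism $f$ to $\mathcal D_W$, by the usual induction. Put $u_k=f_k(v,\dots,v)$. As long as the lower operations vanish on $(v,\dots,v)$, the equation to be solved is
$$
du_k+\sum_{i+j=k}(-1)^{i-1}u_iu_j=f_1\m_k(v,\dots,v).
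$$
Take
$$
u_1=x,\qquad u_2=\nu\theta+\frac{h\xi}{12},\qquad u_4=\frac{\nu\xi}{12},\qquad u_3=u_5=u_6=0.
$$
The element $x$ is central, $du_2=-x^2$, and $du_4=\nu h/12=u_2^2$. So the left side vanishes for $2\le k\le5$. For $k=6$ it equals
$$
-(u_2u_4+u_4u_2)=-\frac{\nu^2}{12}.
$$
This proves the formula for $\m_6$.

{\bf Step 3: The real structure.} Since $A$ is even, a strictly unital minimal structure on it is given by the elements $a_k=\m_k(v,\dots,v)$ with $k$ even. Let $f$ be a strictly unital isomorphism with $f_1={\rm id}$ from one such structure $(a_k)$ to another $(a_k')$. It is given by the elements $\phi_k=f_k(v,\dots,v)$ with $k$ odd. We have
$$
a_4-a_4'=2v\phi_3.
$$
If $a_4=a_4'=0$, then $\phi_3\in\Lambda v$, and
$$
a_6-a_6'=2v\phi_5+\phi_3^2\in\Lambda v.
$$
Compare a real minimal model with the model of Step 2. The first formula shows that its $a_4$ is a multiple of $v$, and so can be removed by a real isomorphism. The second then gives $a_6\equiv-\nu^2/12$ modulo $v$.

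{\bf Step 4: The Massey product.} We work in this real model. A defining system is an odd strictly upper triangular $7\times7$ matrix, for a basis of alternating parity, which solves the Maurer--Cartan equation except in the corner. Its first superdiagonal is $Zv$, where $Z$ is the shift matrix. Up to sign, the Massey product is the set of values of the equation in the corner.

Since $A$ is even, the matrix has the form $Zv+C+C'$. Here $C$ lies on the third superdiagonal, with entries $c_1,\dots,c_4\in A$, and $C'$ lies on the fifth. The only condition is $v(ZC+CZ)=0$, that is, $c_{i+1}\equiv-c_i$ modulo $v$. In particular, defining systems exist.

By \eqref{eq:tensor} we have $\m_6(Zv,\dots,Zv)=-Z^6a_6$ and $\m_2(C,C)=-C^2$. So modulo $v$ the corner is
$$
-a_6-c_1c_4\equiv\frac{\nu^2}{12}+c_1^2.
$$
The real Novikov field is an ordered field, and $\nu\neq0$. Hence this is never zero.
\end{proof}

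\subsection{Isotropic Grassmannians}

The manifold $\IG(2,2r)$ is a smooth hyperplane section of ${\rm Gr}(2,2r)$. It has complex dimension $4r-5$, minimal Chern number $2r-1$ and no odd homology. Its quantum cohomology ring is generated by the special Schubert classes, whose real degrees lie between $2$ and $4r-4$.

We quote the following from \cite{CMPS}. The big quantum cohomology ring of $\IG(2,2r)$ is regular. For $r\ge3$ the small ring has a unique non-reduced factor $A\cong\Lambda[x]/(x^{r-1})$. It is supported at the point where all special Schubert classes vanish.

\begin{proof}[Proof of Corollary \ref{cor:IG}]
(1) The first assertion follows from Theorem \ref{thm:diag} (3), since a direct factor of a formal algebra is formal. For degree reasons, $0$ is a bounding cochain of the diagonal. The factor $A$ is real because it is unique. So for $r=3$ we may choose a real $v$ and apply Theorem \ref{thm:six}.

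(2) The dual variety of ${\rm Gr}(2,2r)$ is the Pfaffian hypersurface. A Lefschetz pencil of hyperplane sections therefore has nodal members, and their vanishing cycles are Lagrangian spheres in $\IG(2,2r)$.

Let $L$ be any Lagrangian sphere, and take $\bb=0$ and $st=0$. Then $L$ is monotone with minimal Maslov number $4r-2>\dim L+1$. For degree reasons it is unobstructed, and $HF(L,L)\cong H(L;\Lambda)$.

The closed-open homomorphism from quantum cohomology to $HF^{\ev}(L,L)=\Lambda$ preserves degrees modulo $4r-2$. Hence it kills the special Schubert classes, and $L$ is a nonzero object of $\F_A$. After a change of variable, the potential of $A$ is $x^r$. As $4r-5$ is odd, Theorem \ref{thm:main} gives $\F_A\simeq\MF(x^r)$. By Corollary \ref{cor:gen}, $L$ split-generates this category.

(3) Two disjoint Lagrangian spheres would be nonzero objects of $\F_A$ with vanishing mutual Floer cohomology. This contradicts Corollary \ref{cor:gen} (1).
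\end{proof}

\end{document}
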